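\documentclass[leqno,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{waist}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{thm}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{thm}\textbf{\thethm. #1} }

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fo}{\mathfrak o}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ih}{{\hat\imath}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
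\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\pr}{pr}

\title{Expanding skeletons and the geometric genus of subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth compact quotient of Drinfeld's symmetric space of dimension $d\ge2$ over a $p$-adic field $F$. We prove that every positive-dimensional subvariety through a very general point of $X$ has geometric genus at least $c\,p_g(X)$, where $c>0$ depends only on $F$ and $d$. More precisely, every curve meeting a certain dense open subset spans a fixed proportion of the space of the canonical map. The bound has the optimal order in towers of covers, and it applies to congruence towers of compact complex ball quotients in every dimension. The proof takes place on the skeleton of $X$. We prove a waist inequality, which says that every covering family has a member meeting a fixed proportion of the chambers of the skeleton. We then show that the canonical system has tropical rank proportional to $p_g(X)$ on any such set.
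\end{abstract}

\maketitle

\section{Introduction}

\para{} We fix a finite extension $F$ of $\Q_p$, with ring of integers $O$, uniformizer $\varpi$ and residue field of order $q$. We also fix an integer $d\ge2$. Unless stated otherwise, all constants depend only on $F$ and $d$.

\para{Skeletons.} A strictly semistable model of a variety $X$ determines a finite polyhedral complex inside the Berkovich space $X^\an$, its skeleton \cite{Ber99}. Gubler, Rabinoff and Werner \cite{GRW16} extended the comparison between skeletons and tropicalizations from curves to all dimensions. Their results describe how rational functions and generically finite morphisms behave on a skeleton. One would like to use this dictionary to turn the shape of the skeleton into theorems about the algebraic geometry of $X$.

\para{The case of curves.} For curves this has been very successful, starting with Baker's specialization lemma \cite{Bak08}. A typical result is the inequality of Cornelissen, Kato and Kool \cite{CKK15}: if the skeleton is an expander graph, then the gonality of the curve is at least proportional to the size of the graph. This is a non-archimedean counterpart of the inequality of Li and Yau \cite{LY82}, which Abramovich applied to modular curves \cite{Abr96}. In a tower of covers with a spectral gap, both inequalities give bounds that are linear in the degree of the cover.

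\para{Towers in higher dimension.} It is known that subvarieties become more complicated as one goes up a congruence tower. Hwang and To \cite{HT02} bound the volume of a subvariety of a locally symmetric variety from below in terms of the injectivity radius; see \cite{Mem23} for ball quotients with cusps. Brunebarbe \cite{Bru20} shows, for all varieties with a quasi-finite period map, that the minimal canonical volume of a subvariety tends to infinity with the level.

These results concern all subvarieties, but they do not give linear growth. For a $k$-dimensional subvariety of a $d$-dimensional ball quotient $X$, the injectivity radius can give at most the order $\operatorname{vol}(X)^{k/d}$. Moreover, for $k\ge2$ it is a separate problem to bound the geometric genus $p_g$, since one has to produce canonical forms and not only pluricanonical ones. The geometric genus of covering families of divisors is studied by Ein and Lazarsfeld in \cite{EL20}.

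\para{Goals.} We use skeletons to obtain linear bounds for the geometric genus of moving subvarieties of every dimension. Let $\Omega$ be Drinfeld's symmetric space of dimension $d$ over $F$. For a torsion-free discrete cocompact subgroup $\Gamma$ of $\PGL_{d+1}(F)$, the quotient $\Gamma\backslash\Omega$ is a smooth projective variety $X_\Gamma$. Its skeleton $S$ is the quotient by $\Gamma$ of the Bruhat--Tits building.

\begin{introA}
There is a constant $c=c(F,d)>0$ such that the following holds for every $X=X_\Gamma$.
\begin{enumerate}
\item There is a dense open subset $U\subset X$ such that, for every subvariety $Z\subset X_{\overline F}$ of positive dimension meeting $U$, the restriction map
\[ H^0(X_{\overline F},K_X)\longrightarrow H^0(Z,K_X|_Z) \]
has rank at least $c\,p_g(X)$.
\item Every subvariety $Z\subset X_{\overline F}$ of positive dimension through a very general point satisfies $p_g(Z)\ge c\,p_g(X)$.
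\end{enumerate}
\end{introA}

There is no assumption on $q$, on the degree of $Z$, or on the injectivity radius. The order of growth in towers is optimal (Remark \ref{sharp}). Familiar varieties behave differently. A smooth hypersurface of degree $e$ in $\PP^{d+1}$ has $p_g$ of order $e^{d+1}$ and is covered by curves of genus less than $e^2$. The $d$-th power of a curve of genus $g$ has $p_g=g^d$ and is covered by curves of genus $g$.

By the uniformization theorems of Rapoport--Zink and Varshavsky, Theorem \ref{main} is also a statement about congruence towers of compact complex ball quotients, in every dimension (Corollary \ref{ball}). Unlike \cite{HT02,Bru20}, it says nothing about subvarieties that are confined to the exceptional locus.

\para{The waist inequality.} Let $N$ be the number of chambers, that is, of $d$-dimensional faces, of $S$. The geometric input is the following statement.

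\begin{introB}
There is a constant $c_0>0$ with the following property. Let $\pi:X'\to X_\Gamma$ be a surjective, generically finite morphism of projective varieties, and let $f:X'\to Y$ be a morphism to a projective variety of dimension less than $d$. Then there is a point $y\in Y^\an$ such that $\pi(f^{-1}(y))$ meets at least $c_0N$ closed chambers of $S$.
\end{introB}

This is an algebraic version of Gromov's waist and overlap inequalities \cite{Gro10}. For large $q$, the work of Kaufman--Kazhdan--Lubotzky \cite{KKL16}, Evra--Kaufman \cite{EK16} and Dotterrer--Kaufman--Wagner \cite{DKW18} gives such an inequality for maps from quotients of the building to $\R^{d-1}$. See \cite{BS24,FL24} for Riemannian results. We need more: our maps are multivalued of unbounded degree, the target $Y^\an$ branches without bound, and $q$ is arbitrary.

We therefore argue differently. To each small set of faces we attach, in a monotone way, an acyclic subcomplex that avoids it. For graphs, such an assignment is a haven in the sense of Seymour and Thomas \cite{SeT93}, and the equivalent notion of a bramble was applied to divisors on graphs in \cite{DG20}. The Hopf trace formula shows that a haven forces a large fibre.

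To construct havens we dilate the chambers of the building, an operation of the kind introduced by Kaufman and Parzanchevski \cite{KP19}. We then combine Garland's method \cite{Gar73} with a hierarchy of thresholds similar to the one in \cite{EK16}.

\para{The tropical rank of the canonical system.} Residues identify canonical forms on $X_\Gamma$ with top-dimensional cycles on $S$. A spectral estimate produces many real cycles on any large set of chambers. Hadamard's inequality then shows that the corresponding integral cycles lose, on average, only a bounded amount of $p$-adic precision. This gives linearly many canonical forms that are tropically independent, in the spirit of Jensen and Payne \cite{JP14}, on any subset of $S$ meeting a fixed proportion of the chambers (Theorem \ref{troprank}). Applying this to the fibre given by Theorem \ref{waist} proves Theorem \ref{main}.

\section{Preliminaries}

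\para{Notation and conventions.}\label{notation} We put $n=d+1$ and normalize $|p|=1/p$. Varieties are integral. The geometric genus of a singular variety is that of a resolution. A property holds at a very general point of $X_{\overline F}$ if it holds outside a countable union of proper subvarieties.

For a proper $F$-variety $Y$, the space $Y^\an$ is compact Hausdorff, and its covering dimension is at most $\dim Y$ \cite[Proposition 1.2.18]{Ber93}. The completed residue field at $y\in Y^\an$ is denoted by $\cH(y)$.

\para{Drinfeld quotients.}\label{drinfeld} The space $\Omega$ is the generic fibre of a strictly semistable formal $O$-scheme $\widehat\Omega$ with an action of $\PGL_n(F)$. The closed strata of its special fibre are smooth projective rational varieties. Its skeleton is the Bruhat--Tits building $\cB$, embedded equivariantly in $\Omega$ \cite{Dri76,Mus78,Ber95}.

From now on $\Gamma\subset\PGL_n(F)$ is discrete, cocompact and torsion-free. Then $\Gamma\backslash\Omega=X^\an$ for a smooth, projective, geometrically connected variety $X=X_\Gamma$ \cite{Mus78,Kur80}. The group $\Gamma$ acts freely on the set of simplices of $\cB$, so $S=\Gamma\backslash\cB\subset X^\an$ is a finite cell complex. We write $N$ for its number of chambers and $Z_d(S,A)=H_d(S,A)$ for its group of $d$-cycles with coefficients in $A$. The points of $S$ are Abhyankar points of rank $d$, so they lie over the generic point of $X$ (compare \cite[\S4]{GRW16}).

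We use two further results.
\begin{enumerate}
\item In degrees different from $d$, the Betti numbers of $X$ are those of $\PP^d$ \cite[\S5]{SS91}. Hence $H^i(X,\cO_X)=0$ for $0<i<d$.
\item Call a chamber of $S$ \emph{$r$-good} if the union of the closed chambers at gallery distance at most $r$ from one of its lifts maps injectively to $S$. For fixed $r$, the proportion of $r$-good chambers tends to $1$ as $N\to\infty$, uniformly in $\Gamma$. This is the Benjamini--Schramm convergence proved by Gelander and Levit \cite[Theorem 1.1 and \S3]{GL18}.
\end{enumerate}

\para{Residues.}\label{residues} The relative logarithmic canonical bundle $\omega$ of $\widehat\Omega$ defines an invariant continuous metric on $K_\Omega$, and hence on $K_X$. We write $\|s\|(z)$ for the norm of a $d$-form $s$ at $z$. At a vertex of $\cB$ this norm lies in $|F|$, and on a closed chamber it attains its maximum at a vertex. For $s\in H^0(X,K_X)$ let $\|s\|_S$ be the maximum over $S$.

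Let $\sigma$ be an oriented chamber. The points of $\Omega$ that retract to its interior form an open polyannulus with coordinates $t_1,\dots,t_d$. There we can write
\[ s=\sum_{\nu\in\Z^d}a_\nu t^\nu\,\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_d}{t_d}, \]
and we put $\Res_\sigma(s)=a_0$. This is equivariant, and the residue theorem says that $\sigma\mapsto\Res_\sigma(s)$ is a cycle \cite{ST97,dS01}. So we have a linear map
\[ \Res:H^0(X,K_X)\longrightarrow Z_d(S,F). \]
For $z$ in the interior of $\sigma$ we have $\|s\|(z)=\max_\nu|a_\nu t^\nu(z)|$. By continuity,
\begin{equation}\label{resbound}
|\Res_\sigma(s)|\le\|s\|(z)\quad\text{for all $z$ in the closed chamber $\sigma$.}
\end{equation}

\section{Havens and correspondences}

In this section $\Sigma$ is a non-empty finite $\Delta$-complex whose closed faces are embedded simplices. An \emph{upper set} is a set $W$ of faces such that every face containing a member of $W$ is in $W$. The faces outside an upper set form a subcomplex.

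\begin{defn}
An \emph{$e$-haven} on $\Sigma$ consists of a collection $\cS$ of upper sets, closed under intersection, and of non-empty subcomplexes $L(W)$ for $W\in\cS$, such that:
\begin{enumerate}
\item no face of $L(W)$ belongs to $W$;
\item $L(W')\subset L(W)$ whenever $W\subset W'$;
\item $\widetilde H_k(L(W),\Q)=0$ for $0\le k<e$.
\end{enumerate}
\end{defn}

\begin{prop}\label{trace}
Suppose that $\widetilde H_k(\Sigma,\Q)=0$ for $0\le k\le e$, and let $(\cS,L)$ be an $e$-haven on $\Sigma$. Let $Y$ be a compact Hausdorff space of covering dimension at most $e$, and let $g:\Sigma\to\Sym^\nu Y$ be continuous, with $\nu\ge1$. For $y\in Y$ let $W(y)$ be the set of closed faces containing a point $x$ such that $y$ occurs in $g(x)$. Then $W(y)\notin\cS$ for some $y$.
\end{prop}

\begin{proof}
Suppose that all $W(y)$ are in $\cS$. For each face $\sigma$ the set $\{y:\sigma\in W(y)\}$ is compact. Hence $U_y=\{y':W(y')\subset W(y)\}$ is an open neighbourhood of $y$. Choose a finite open cover $(U_\alpha)$ of $Y$ with $U_\alpha\subset U_{y_\alpha}$ whose nerve $T$ has dimension at most $e$. Let $u:Y\to T$ be the map given by a subordinate partition of unity. For a simplex $\tau$ of $T$ and a face $\sigma$ of $\Sigma$ put
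\[ W_\tau=\bigcap_{\alpha\in\tau}W(y_\alpha)\in\cS,\qquad T_\sigma=\{\tau:\sigma\in W_\tau\}. \]
Then $T_\sigma$ is a subcomplex of $T$ that increases with $\sigma$. If $\sigma\in W(y)$ and $y\in U_\alpha$, then $\sigma\in W(y_\alpha)$. So $\Sym^\nu(u)\circ g$ maps $\sigma$ into $\Sym^\nu T_\sigma$.

We construct two maps of rational chain complexes. Order the vertices of $T$ and regard it as a simplicial set. Symmetric powers commute with geometric realization, and the simplicial chains of $\Sym^\nu T_\sigma$ include into its singular chains by a quasi-isomorphism. By induction on $\dim\sigma$ we can therefore replace $\Sym^\nu(u)\circ g$, up to chain homotopy, by a chain map sending each $\sigma$ to a simplicial chain of $\Sym^\nu T_\sigma$. We compose it with the chain map $(\tau_1,\dots,\tau_\nu)\mapsto\sum\tau_i$. This gives
\[ \phi:C_\bullet(\Sigma)\to C_\bullet(T),\qquad\phi(\sigma)\in C_\bullet(T_\sigma), \]
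and $\phi$ multiplies the augmentation by $\nu$.

Next, the complexes $L(W_\tau)$ increase with $\tau$, are non-empty, and have no reduced homology below degree $e$. As $\dim T\le e$, induction on $\dim\tau$ gives an augmentation-preserving chain map
\[ \psi:C_\bullet(T)\to C_\bullet(\Sigma),\qquad\psi(\tau)\in C_\bullet(L(W_\tau)). \]

If $\sigma$ occurs in $\psi(\tau)$, then $\sigma\notin W_\tau$, so $\tau$ does not occur in $\phi(\sigma)$. Thus $\phi\psi$ has zero diagonal, and its Lefschetz number is zero. On the other hand, $\phi\psi$ vanishes on $H_k(T)$ for $0<k\le e$, because it factors through $H_k(\Sigma)=0$. Its trace on $H_0(T)$ equals the trace of $\psi\phi$ on $H_0(\Sigma)=\Q$, which is $\nu$. This contradicts the Hopf trace formula.
\end{proof}

The next statement applies to the skeleton of any semistable model.

\begin{cor}\label{corr}
Let $\Sigma$ and $(\cS,L)$ be as in Proposition \ref{trace}. Let $X$ be any proper $F$-variety, and let $\kappa:\Sigma\to X^\an$ be a continuous map whose image lies over the generic point of $X$. Let $\pi:X'\to X$ and $f:X'\to Y$ be morphisms of proper varieties, with $\pi$ surjective and generically finite and with $\dim Y\le e$. Then for some $y\in Y^\an$ the set of closed faces $\sigma$ such that $\kappa(\sigma)$ meets $\pi(f^{-1}(y))$ does not belong to $\cS$.
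\end{cor}

\begin{proof}
The map $\pi$ is finite \'etale, of degree $\nu$ say, over a dense open subset $X_0\subset X$, and $\kappa(\Sigma)\subset X_0^\an$. For $x\in X_0^\an$ put
\[ h(x)=\sum_{\pi(x')=x}[\cH(x'):\cH(x)]\cdot f(x')\in\Sym^\nu Y^\an. \]
The preimage of a small connected neighbourhood of $x$ is a disjoint union of arbitrarily small neighbourhoods of the points $x'$, which are finite \'etale over it of degrees $[\cH(x'):\cH(x)]$. So $h$ is continuous. Apply Proposition \ref{trace} to $h\circ\kappa$, using the dimension bound in \ref{notation}.
\end{proof}

\section{The dilated skeleton}

\para{Construction.}\label{dilated} Let $G=\SL_n(F)$. Its image in $\PGL_n(F)$ is an open normal subgroup of finite index, so the preimage $\widetilde\Gamma\subset G$ of $\Gamma$ is a cocompact lattice. Let $M=\widetilde\Gamma\backslash G$, with its invariant probability measure $\mu$.

Fix an integer $R\ge1$ and put $\fo=O/\varpi^R$. Define lattices
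\[ \Lambda_i=\varpi^{-R}O^i\oplus O^{n-i}\quad(0\le i\le n),\qquad\Lambda_{i+n}=\varpi^{-R}\Lambda_i. \]
Their classes $v_i$, for $i\in\Z/n$, are the vertices of the standard chamber dilated by the factor $R$. For $I\subset\Z/n$ let $G_I\subset G$ be the subgroup fixing every $v_i$ with $i\in I$. Thus $G_\emptyset=G$, and $G_I$ is compact open for $I\neq\emptyset$. Let $E_I$ be the orthogonal projection of $L^2(M)$ onto the $G_I$-invariant functions. We write $\ih$ for the complement of $\{i\}$ in $\Z/n$.

Let $\Sigma=\Sigma_R$ be the $\Delta$-complex whose faces of \emph{type} $I\ne\emptyset$ are the $G_I$-orbits in $M$. For $J\subset I$, the $J$-face of $mG_I$ is $mG_J$. The vertices of a face have distinct types, so closed faces are embedded. Sending $\widetilde\Gamma gG_I$ affinely to the convex hull of the points $gv_i$, $i\in I$, defines a continuous map
\[ \kappa:\Sigma\longrightarrow S. \]
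For $R=1$ this is the finite Galois covering $\widetilde\Gamma\backslash\cB\to S$.

Let $C_0$ be the number of chambers at a vertex of $\cB$, and let $\iota$ be the degree of this covering. For every $R$ there are $\iota N/C_0$ vertices of $\Sigma$ of each type. They all have the same measure, and at most $\iota$ of them lie over a given vertex of $S$. Therefore:
\begin{equation}\label{atoms}
\text{the vertices of a given type over a given vertex of $S$ have total measure}\le C_0/N.
\end{equation}

\para{Flags.}\label{flags} A \emph{flag} in $\fo^m$ is a chain $0=V_0\subset V_1\subset\dots\subset V_m=\fo^m$ of free direct summands with $V_i$ of rank $i$. In a uniformly random flag, $V_1,V_2,\dots$ is a Markov chain.

A non-empty set $J$ cuts $\Z/n$ into arcs. For an arc $[a,b]$, the lattices $\Lambda_a\subset\dots\subset\Lambda_b$ give a flag in $\Lambda_b/\Lambda_a\cong\fo^{b-a}$. The group $G_J$ acts transitively on the product over all arcs of the sets of flags, since it contains a block-diagonal copy of $\prod\SL_{b-a}(O)$. The stabilizer of the standard flags is $G_{\Z/n}$.

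So on each $G_J$-orbit in $M$ we may regard $G_{\Z/n}$-invariant functions as functions of independent uniformly random flags, one for each arc. Then $E_J$ is the expectation. For $i\notin J$, a $G_{J\cup i}$-invariant function depends only on the member with index $i$, and $E_\ih$ averages over this member with all others fixed.

Since $\Gamma$ is torsion-free, $G_J$ acts freely on $M$ modulo the centre of $G$. Hence a face of type $J\cup i$ occupies a proportion $[G_J:G_{J\cup i}]^{-1}\le q^{-R}$ of its $J$-face.

\medskip
We put $[a]=q^{a/2}-q^{-a/2}$. The inductive step in the next lemma is a variant of Oppenheim's descent of spectral gaps \cite{Opp18}.

\begin{lem}\label{correlation}
Let $V_\bullet$ be a uniformly random flag in $\fo^m$, and let $0<i<j<m$. If $f(V_i)$ and $g(V_j)$ are real functions of mean zero, then
\[ \langle f,g\rangle^2\le\frac{[i]\,[m-j]}{[j]\,[m-i]}\,\|f\|^2\|g\|^2. \]
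\end{lem}

\begin{proof}
By the Markov property, and since the bound is multiplicative, we may assume $j=i+1$. Let $\gamma(a,b)$ be the best constant for $i=a$ and $m=a+b+1$. We must show that
\[ \gamma(a,b)\le\frac{[a][b]}{[a+1][b+1]}. \]

First let $a=b=1$. Then $\gamma(1,1)$ is the largest eigenvalue, on functions of mean zero, of the random walk that moves a point $x$ of $\PP^2(\fo)$ to a random point $x'$ on a random line through $x$. For $1\le l\le R$ we have $x'\equiv x$ modulo $\varpi^l$ with probability $p_l=1/((q+1)q^{l-1})$. Given the exact order of congruence, $x'$ is uniformly distributed. Consider the functions that factor through $\PP^2(O/\varpi^l)$ and have mean zero on each class modulo $\varpi^{l-1}$. They form an eigenspace. For $l=1$ its eigenvalue is
\[ \frac1{q+1}-\frac q{q+1}\cdot\frac1{q^2+q}=\frac q{(q+1)^2}=\frac{[1]^2}{[2]^2}. \]
For $l\ge2$ its eigenvalue is at most $p_l\le q/(q+1)^2$. This settles the case $a=b=1$.

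We now use induction on $a+b$. By duality $\gamma(a,b)=\gamma(b,a)$, so we may assume $b\ge2$. Let $\lambda^2=\gamma(a,b)$. We have $\lambda<1$, because the stabilizers of $V_a$ and $V_{a+1}$ generate $\SL_m(\fo)$. Choose $f(V_a)$ and $g(V_{a+1})$ of mean zero and norm one with
\[ \mathbf E[f\mid V_{a+1}]=\lambda g,\qquad\mathbf E[g\mid V_a]=\lambda f. \]
Put $h=\mathbf E[g\mid V_{a+2}]$ and $t=\|h\|^2\le1$. Then $\mathbf E[f\mid V_{a+2}]=\lambda h$ and $\langle f,h\rangle=\lambda t$.

Conditionally on $V_{a+2}$, the average covariance of $f$ and $g$ is $\lambda(1-t)$, and their average variances are $1-\lambda^2t$ and $1-t$. So
\[ \lambda^2(1-t)\le\gamma(a,1)(1-\lambda^2t). \]
Conditionally on $V_a$, the average covariance of $g$ and $h$ is $t(1-\lambda^2)$. Their average variances are $1-\lambda^2$ and at most $t-\lambda^2t^2$. So $t(1-\lambda^2)\le\gamma(1,b-1)(1-\lambda^2t)$, or equivalently
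\[ 1-t\ge(1-\gamma(1,b-1))(1-\lambda^2t). \]
Together these give $\lambda^2(1-\gamma(1,b-1))\le\gamma(a,1)$. The induction hypothesis and the identity $[2][b]-[1][b-1]=[1][b+1]$ finish the proof.
\end{proof}

The following is a standard estimate for matrix coefficients.

\begin{lem}\label{mixing}
If $f\in L^2(M)$ is $G_{\{i\}}$-invariant and has mean zero, then $\|E_\ih f\|\le2q^{-R/4}\|f\|$.
\end{lem}

\begin{proof}
We prove this in any unitary representation of $G$ without invariant vectors. An element of $\GL_n(F)$ permutes the $v_i$ cyclically, so we may assume $i=1$. Consider $\SL_2(F)\ltimes F^2\subset\SL_3(F)\subset G$, in the upper left corner. The groups $G_{\hat1}$ and $G_{\{1\}}$ contain the stabilizers in $\SL_2(F)$ of two vertices at distance $R$ in its tree.

By the Howe--Moore theorem \cite{HM79} there are no $F^2$-invariant vectors. The spectral measure of $F^2$ therefore gives an $\SL_2(F)$-equivariant projection-valued measure $P$ on $\PP^1(F)$. Let $\xi$ and $\xi'$ be unit vectors fixed by $G_{\hat1}$ and $G_{\{1\}}$ respectively. By invariance, $\|P(\cdot)\xi\|^2$ and $\|P(\cdot)\xi'\|^2$ are the visual measures from the two vertices. Cutting the tree at a middle edge between these vertices gives a partition $\PP^1(F)=D\sqcup D'$ with $\|P(D)\xi\|^2\le q^{-R/2}$ and $\|P(D')\xi'\|^2\le q^{-R/2}$. Hence $|\langle\xi,\xi'\rangle|\le2q^{-R/4}$.
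\end{proof}

\para{Cochains.} The augmented real cochain complex of $\Sigma$ is
\[ C^k=\bigoplus_{|I|=k+1}L^2(M)^{G_I}\qquad(-1\le k\le d), \]
and we give it the orthogonal sum of the inner products. Order the types as $0,\dots,d$ and put $\epsilon(i,J)=(-1)^{\#\{j\in J:j<i\}}$. The differential and its adjoint are
\[ (\delta\alpha)_I=\sum_{i\in I}\epsilon(i,I\setminus i)\,\alpha_{I\setminus i},\qquad(\delta^*\alpha)_J=\sum_{i\notin J}\epsilon(i,J)\,E_J\alpha_{J\cup i}. \]
For $R=1$, the next result contains the vanishing theorem of Garland and Casselman \cite{Gar73,Cas74}. A local proof of that theorem for all $q$ was given by Grinbaum-Reizis and Oppenheim \cite{GO19}. What we need is a gap that is independent of $R$.

\begin{prop}\label{gap}
Suppose that $1\le k<d$, or that $k=0$ and $R\ge8$. Then for all $\alpha\in C^k$,
\[ \|\delta\alpha\|^2+\|\delta^*\alpha\|^2\ge\tfrac1{20}\|\alpha\|^2. \]
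\end{prop}

\begin{proof}
For $|J|=k$ and $i\notin J$ put $\alpha_{J,i}=\epsilon(i,J)\alpha_{J\cup i}$ and $\beta_{J,i}=\alpha_{J,i}-E_J\alpha_{J,i}$. Expanding the squares gives
\begin{align*}
\|\delta\alpha\|^2&=(d-k)\|\alpha\|^2-\sum_J\sum_{i\ne j}\langle\alpha_{J,i},\alpha_{J,j}\rangle,\\
\|\delta^*\alpha\|^2&\ge\sum_J\sum_{i\ne j}\langle E_J\alpha_{J,i},E_J\alpha_{J,j}\rangle.
\end{align*}
So it is enough to prove
\begin{equation}\label{cross}
\sum_J\sum_{i\ne j}|\langle\beta_{J,i},\beta_{J,j}\rangle|\le\tfrac{19}{20}(d-k)\|\alpha\|^2.
\end{equation}
For $k=0$, Lemma \ref{mixing} bounds the left side by $2q^{-R/4}d\|\alpha\|^2\le\frac d2\|\alpha\|^2$.

Let $k\ge1$. If $i$ and $j$ lie in different arcs of $J$, then $\langle\beta_{J,i},\beta_{J,j}\rangle=0$ by \ref{flags}. Suppose that they lie in the same arc, with $i$ before $j$, and cut it into pieces of lengths $a',a,b$. Lemma \ref{correlation} and the inequality of arithmetic and geometric means give
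\[ 2|\langle\beta_{J,i},\beta_{J,j}\rangle|\le\frac{[b]}{[a+b]}\|\alpha_{J\cup i}\|^2+\frac{[a']}{[a'+a]}\|\alpha_{J\cup j}\|^2. \]
Now fix $I$ with $|I|=k+1$ and collect the coefficients of $\|\alpha_I\|^2$. Each $j\notin I$ contributes twice, namely when $J$ is obtained from $I$ by removing one of the two neighbours of $j$ in $I$. If these neighbours are at distances $a$ and $b$ from $j$, the total contribution is
\[ \frac{[a]+[b]}{[a+b]}=\frac{q^{-a/2}+q^{-b/2}}{1+q^{-(a+b)/2}}\le\frac{2\sqrt2}3<\frac{19}{20}. \]
There are $d-k$ such $j$, and \eqref{cross} follows.
\end{proof}

Correlations inside a flag do not tend to zero as $R$ grows. They do become small for small sets.

\begin{lem}\label{smallsets}
For every $\varepsilon>0$ there are $\eta(\varepsilon)>0$ and $R(\varepsilon)$ with the following property. Let $R\ge R(\varepsilon)$, let $J\subset\Z/n$ be possibly empty, and let $i\notin J$. If $A\subset M$ is $G_{J\cup i}$-invariant and $E_J1_A\le\eta(\varepsilon)$ everywhere, then
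\[ \|E_\ih1_A\|\le\varepsilon\,\mu(A)^{1/2}. \]
\end{lem}

\begin{proof}
If $J=\emptyset$, Lemma \ref{mixing} gives $\|E_\ih1_A\|^2\le\mu(A)^2+4q^{-R/2}\mu(A)$, which suffices.

If $J\ne\emptyset$ we work on one $G_J$-orbit. By \ref{flags}, $A$ is then a set of summands of rank $k$ in $\fo^m$, of density at most $\eta$, where $0<k<m\le n$. Let $V_\bullet$ be a random flag, and let $V_k'$ be a second random summand of rank $k$ between $V_{k-1}$ and $V_{k+1}$. Then $\|E_\ih1_A\|^2$ is the probability that $V_k$ and $V_k'$ both lie in $A$.

The Grassmannian is covered by at most $2^n$ standard charts $\Hom(\fo^k,\fo^{m-k})$, each of density at least $2^{-n}$. By the triangle inequality we may assume, after changing $\varepsilon$, that $A$ lies in one chart. Let $a\le2^n\eta$ be its density in that chart. If $V_k$ is the graph of $x$, then $V_{k-1}$ is given by a random unimodular linear form $u$ on $\fo^k$, and $V_{k+1}$ by an independent random unimodular vector $v\in\fo^{m-k}$. The summands between them that lie in the chart are the graphs of $x+tvu$ with $t\in\fo$. So it suffices to bound
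\[ \mathbf P(x\in A,\ x+tvu\in A)=\sum_y|\widehat{1_A}(y)|^2\;\mathbf P(uyv=0) \]
by $\varepsilon^2a$. Here $x$ and $t$ are uniform, and the additive characters of the chart are indexed by $y\in\Hom(\fo^{m-k},\fo^k)$ through the trace pairing.

Fix $l\ge1$. At most $q^{2ln^2}$ matrices $y$ are killed by $\varpi^{2l}$, and each contributes at most $a^2$. Write any other $y$ as $\varpi^{R-h}y_0$ with $h>2l$ and $y_0\not\equiv0$ modulo $\varpi$. The probability that $y_0v\equiv0$ modulo $\varpi^l$ is at most $q^{-l}$. If this does not happen, the probability that $uy_0v\equiv0$ modulo $\varpi^h$ is at most $q^{-l}$. By Parseval's identity the sum is therefore at most $q^{2ln^2}a^2+2q^{-l}a$. Choose first $l$ large and then $\eta$ small.
\end{proof}

\section{The waist inequality}

For a set $W$ of faces of $\Sigma$, let $W_I\subset M$ be the union of the orbits that are faces of type $I$ in $W$. If $W$ is an upper set, then $W_J\subset W_I$ for $J\subset I$, and we put $\mu(W)=\mu(W_{\Z/n})$.

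\begin{prop}\label{haven}
There are constants $R\ge8$, $N_0$ and $c'>0$ such that, if $N\ge N_0$, there is a $d$-haven on $\Sigma_R$ defined on all upper sets $W$ with $\mu(W)\le c'$.
\end{prop}

\begin{proof}
\emph{Step 1: constants.} Put $C=n4^n$, $w_{d+1}=1$ and $\eta_d=1/(40n^2)$. For $j=d,\dots,1$ define successively
\[ w_j=\frac{4Cw_{j+1}}{\eta_j},\qquad\varepsilon_{j-1}=\frac1{dw_j},\qquad\eta_{j-1}=\min\{\eta_j,\tfrac12\eta(\varepsilon_{j-1})\}, \]
with $\eta(\cdot)$ as in Lemma \ref{smallsets}. Choose $R\ge8$ with $R\ge R(\varepsilon_l)$ for all $l$ and $q^{-R}\le\eta_0$. Put $N_0=C_0/\eta_0$ and $c'=\eta_0/w_1$. By \eqref{atoms}, each vertex of $\Sigma$ has measure at most $\eta_0$.

\emph{Step 2: saturation.} Let $Q$ be an upper set. Call a face $\sigma\notin Q$ of type $I$ \emph{heavy} if $E_I1_{Q_{I\cup i}}>\eta_{|I|}$ on $\sigma$ for some $i\notin I$. Call $Q$ \emph{saturated} if there is no heavy face. The set of all faces is saturated, and so is any intersection of saturated sets. Hence every upper set $W$ lies in a smallest saturated upper set $\overline W$. Let $L(W)$ be the complement of $\overline W$. Conditions (1) and (2) in the definition of a haven are clear.

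\emph{Step 3: acyclicity.} Write $L=L(W)$ and $Q=\overline W$. Let $0\le k<d$, and let $\alpha$ be a harmonic $k$-cochain of the augmented complex of $L$, for the induced inner products. Extend $\alpha$ by zero to $\Sigma$. Then $\delta^*\alpha=0$, because $L$ is a subcomplex, and $\delta\alpha$ is supported on $Q$. As $Q$ is saturated,
\[ \|\delta\alpha\|^2\le n\sum_{|I|=k+1}\sum_{i\notin I}\|\alpha_I1_{Q_{I\cup i}}\|^2\le n^2\eta_d\|\alpha\|^2=\tfrac1{40}\|\alpha\|^2. \]
Proposition \ref{gap} forces $\alpha=0$. So $\widetilde H_k(L,\Q)=0$.

\emph{Step 4: $L(W)$ is non-empty if $\mu(W)\le c'$.} Start with $Q=W$. As long as there is a heavy face, select one of minimal dimension and add to $Q$ all faces containing it. The process ends with a saturated set. At any stage let $A_I\subset M$ be the union of the faces of type $I$ selected so far, and put $m_j=\sum_{|I|=j}\mu(A_I)$. Note that $m_{d+1}=0$. We claim that $m_1\le\eta_0$ at every stage.

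Suppose that this holds before some step. After the step we have
\begin{equation}\label{density}
E_J1_{A_{J\cup i}}\le2\eta_{|J|}\qquad\text{for all $J$ and all $i\notin J$.}
\end{equation}
For $J=\emptyset$ this holds because a vertex has measure at most $\eta_0$. For $J\ne\emptyset$, consider a face $\rho$ of type $J$ and the last time that a face of type $J\cup i$ containing $\rho$ was selected. Just before that time, $\rho$ was not in $Q$, and it was not heavy, by minimality. So the density on $\rho$ was at most $\eta_{|J|}$. By \ref{flags} it then increased by at most $q^{-R}$. This proves \eqref{density}.

Let $\sigma$ be a selected face of type $I$, with $|I|=j$, which was heavy because of the index $i$. Consider a face of type $I\cup i$ that contains $\sigma$ and was in $Q$ when $\sigma$ was selected. Either it lies in $W$, or it contains a face selected earlier. The type of that earlier face includes $i$, since $\sigma$ was not yet in $Q$. Summing over $\sigma$ gives
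\[ \eta_j\,\mu(A_I)\le\sum_{i\notin I}\Big(\mu(W)+\mu(A_{I\cup i})+\sum_{J\subsetneq I}\mu(A_I\cap A_{J\cup i})\Big). \]
The set $A_I$ is $G_\ih$-invariant. So by \eqref{density} and Lemma \ref{smallsets},
\[ \mu(A_I\cap A_{J\cup i})=\langle1_{A_I},E_\ih1_{A_{J\cup i}}\rangle\le\varepsilon_{|J|}\sqrt{m_j\,m_{|J|+1}}. \]
Summing over $I$ we obtain, for $1\le j\le d$,
\[ \eta_jm_j\le C\Big(\mu(W)+m_{j+1}+\sum_{l=0}^{j-1}\varepsilon_l\sqrt{m_jm_{l+1}}\Big). \]
Let $t=\max_{1\le j\le d}m_j/w_j$, and take $j$ attaining the maximum. Since $w_j\le w_{l+1}$ for $l<j$, the last sum is at most $t\sum_{l<j}\varepsilon_lw_{l+1}\le t$. Hence
\[ 4w_{j+1}t\le\mu(W)+w_{j+1}t+t, \]
so $t\le\mu(W)$. Thus $m_1\le w_1c'=\eta_0$, which proves the claim.

At the end of the process, the vertices of a given type in $Q$ have measure at most $\mu(W)+\eta_0<1$. Since $\overline W\subset Q$, the complex $L(W)$ is non-empty.
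\end{proof}

\begin{thm}[Waist inequality]\label{waist}
There is a constant $c_0>0$ with the following property. Let $\pi:X'\to X_\Gamma$ be a surjective, generically finite morphism of projective varieties, and let $f:X'\to Y$ be a morphism to a projective variety of dimension less than $d$. Then there is a point $y\in Y^\an$ such that $\pi(f^{-1}(y))$ meets at least $c_0N$ closed chambers of $S$.
\end{thm}

\begin{proof}
Some fibre meets $S$, so we may assume $N\ge N_0$. Take $\Sigma=\Sigma_R$ and the haven of Proposition \ref{haven}, which is in particular a $(d-1)$-haven. By Proposition \ref{gap}, $\widetilde H_k(\Sigma,\Q)=0$ for $k\le d-1$. Corollary \ref{corr} gives a point $y$ such that the $d$-dimensional faces whose image under $\kappa$ meets $\pi(f^{-1}(y))$ have measure greater than $c'$.

If the image of a $d$-dimensional face meets a given closed chamber of $S$, then its vertex of type $0$ maps to one of a bounded number of vertices of $S$. By \eqref{atoms}, such faces have total measure at most $C'/N$ for a constant $C'$. So at least $c'N/C'$ closed chambers meet $\pi(f^{-1}(y))$.
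\end{proof}

\section{Canonical forms on the skeleton}

The first two results of this section belong to the known theory of bounded forms on $\Omega$ \cite{ST97,IS01}. We prove them in the form that we need.

\begin{lem}\label{local}
Let $s$ be a $d$-form on $\Omega$ and let $v$ be a vertex of $\cB$. Suppose that $\|s\|\le1$ at $v$ and at its neighbours, and that $|\Res_\sigma(s)|<1$ for all chambers $\sigma$ containing $v$. Then $\|s\|(v)\le|\varpi|$.
\end{lem}

\begin{proof}
Let $D_v$ be the component of the special fibre corresponding to $v$. The special fibre is reduced, so $s$ is a section of $\omega$ near $D_v$. It restricts to a logarithmic $d$-form on $D_v$, and by iterated Poincar\'e residues to a logarithmic top form on each closed stratum in $D_v$. On the point corresponding to $\sigma$ this is the reduction of $\pm\Res_\sigma(s)$, which is zero.

Suppose that these forms vanish on all strata of dimension $k-1$. Then the form on a stratum of dimension $k\ge1$ has no poles, and so it vanishes because the stratum is rational. By induction $s$ vanishes on $D_v$.
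\end{proof}

\begin{prop}\label{iso}
The map $\Res:H^0(X,K_X)\to Z_d(S,F)$ is an isomorphism, and $\|s\|_S=\max_\sigma|\Res_\sigma(s)|$. In particular $p_g(X)\le N$.
\end{prop}

\begin{proof}
The equality of norms follows from \eqref{resbound} and Lemma \ref{local}. It remains to compare dimensions.

Suppose first that $\Gamma$ preserves types. Then $\Gamma\backslash\widehat\Omega$ is strictly semistable with dual complex $S$, and all its strata have $\chi(\cO)=1$. So $\chi(\cO_X)=\chi(S)$. Both sides are multiplicative in finite covers, so this holds for every $\Gamma$. For $0<i<d$ we have $H^i(X,\cO_X)=0$ by \ref{drinfeld}(1), and $H_i(S,\Q)=0$ by Proposition \ref{gap} with $R=1$ and transfer. Hence $p_g(X)=\dim H_d(S,\Q)$.
\end{proof}

Orient the chambers of $S$. For a set $\cC$ of chambers, let $\pr_\cC:Z_d(S,\Z)\to\Z^\cC$ be the projection.

\begin{lem}\label{rank}
There are constants $r$ and $c_1>0$ such that $\pr_\cC$ has rank at least $c_1|\cC|$ for every set $\cC$ of $r$-good chambers.
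\end{lem}

\begin{proof}
We use the standard Euclidean norms on real chains. Let $\Pi$ be the orthogonal projection onto $Z_d(S,\R)$. Apply Proposition \ref{gap} with $R=1$ and $k=d-1$. It shows that the non-zero singular values of $\delta:C^{d-1}\to C^d$, and hence of its adjoint, are at least $20^{-1/2}$. Passing to the standard norms multiplies them by $(q+1)^{1/2}$. Taking invariants under the covering group of $\Sigma_1\to S$ gives
\begin{equation}\label{near}
\|\gamma-\Pi\gamma\|\le\sqrt{20}\,\|\partial\gamma\|\qquad\text{for every $d$-chain $\gamma$ on $S$.}
\end{equation}

Fix a chamber $\sigma_0$ of $\cB$, and orient all chambers of $\cB$ by the order of the types. Consider the Steinberg cycle $\gamma_0(\sigma)=(-q)^{-\ell(\sigma)}$, where $\ell$ is the gallery distance from $\sigma_0$. It is a cycle, because each panel lies in one chamber at some distance $l$ and in $q$ chambers at distance $l+1$. It is square summable, because the number of chambers at distance $l$ is $q^l$ times a function of polynomial growth. Choose $r$ such that its truncation to $\ell\le r$ has boundary of norm at most $1/10$.

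Let $\sigma$ be an $r$-good chamber of $S$. Transport the truncation to a chain $\gamma$ on $S$ centred at $\sigma$. By \eqref{near}, $|\langle\Pi\gamma,\sigma\rangle|\ge1/2$. Hence
\[ \langle\Pi\sigma,\sigma\rangle=\|\Pi\sigma\|^2\ge\frac1{4\|\gamma_0\|^2}=:c_1. \]
The principal submatrix of $\Pi$ indexed by $\cC$ has the same rank as $\pr_\cC$. Its eigenvalues lie in $[0,1]$ and its trace is at least $c_1|\cC|$. The claim follows.
\end{proof}

\begin{thm}\label{troprank}
For every $a>0$ there are $c(a)>0$ and $N(a)$ with the following property. Let $N\ge N(a)$, and let $\Theta\subset S$ be a subset meeting at least $aN$ closed chambers. Then there are $t\ge c(a)N$ points $z_1,\dots,z_t\in\Theta$ and forms $s_1,\dots,s_t\in H^0(X,K_X)$ such that $\|s_i\|(z_i)>0$ and
\[ \|s_i\|(z_j)\le\|s_i\|(z_i)\quad\text{for all $i,j$, with strict inequality if $j<i$.} \]
\end{thm}

\begin{proof}
\emph{Step 1: independent chambers.} By \ref{drinfeld}(2), for large $N$ the set $\Theta$ meets at least $aN/2$ chambers that are $r$-good. By Lemma \ref{rank} we can choose among them a set $\cC$ of cardinality $b\ge c_1aN/2$ such that $\pr_\cC$ has finite cokernel. For each $\sigma\in\cC$ choose a point $z_\sigma\in\Theta\cap\sigma$.

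\emph{Step 2: bounded loss of precision.} Let $\cC'$ be the set of the remaining chambers. The boundary map identifies the cokernel of $\pr_\cC$ with $\partial(\Z^{\cC\cup\cC'})/\partial(\Z^{\cC'})$. This finite group lies in the torsion subgroup of $C_{d-1}(S,\Z)/\partial(\Z^{\cC'})$. The order of that torsion subgroup divides a non-zero minor of $\partial$. The columns of $\partial$ have norm at most $n$, so by Hadamard's inequality the order is at most $n^N$. (This way of bounding torsion is due to Gabber; see \cite{Sou99}.)

By the theory of elementary divisors, there are a basis $e_1,\dots,e_b$ of $\Z^\cC$, integral cycles $\gamma_j$ and positive integers $a_j$ with
\[ \pr_\cC(\gamma_j)=a_je_j,\qquad\prod_ja_j\le n^N. \]
At least half of the $a_j$ are at most $n^{2N/b}$. These have $p$-adic absolute value at least $\theta:=n^{-4/(c_1a)}$. Let $V'\subset H^0(X,K_X)$ be spanned by the forms $\Res^{-1}(\gamma_j)$ for these $j$. Then $\dim V'\ge b/2$.

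Let $s\in V'$, with $\Res(s)=\sum\lambda_j\gamma_j$. Proposition \ref{iso} gives $\|s\|_S\le\max|\lambda_j|$. Since the $e_j$ form a $\Z$-basis, $\max_{\sigma\in\cC}|\Res_\sigma(s)|=\max|\lambda_ja_j|$. With \eqref{resbound} we conclude that
\begin{equation}\label{lower}
\max_{\sigma\in\cC}\|s\|(z_\sigma)\ge\theta\,\|s\|_S\qquad\text{for all }s\in V'.
\end{equation}

\emph{Step 3: making a form small on one chamber.} Choose $k$ with $|\varpi|^k<\theta$. For $\sigma\in\cC$ choose a lift to $\cB$. Let $V_\sigma\subset H^0(X,K_X)$ be the space of forms whose residues vanish at all chambers having a vertex within distance $k$ of this lift. Its codimension is bounded by a number $D$ depending only on $F$, $d$ and $a$.

Let $s\in V_\sigma$ with $\|s\|_S=1$. By Lemma \ref{local} and induction on $j\le k$, we have $\|s\|\le|\varpi|^j$ at all vertices within distance $k-j$ of the lift. Therefore
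\begin{equation}\label{upper}
\|s\|(z_\sigma)<\theta\,\|s\|_S\qquad\text{for all non-zero }s\in V_\sigma.
\end{equation}

\emph{Step 4: selection.} Suppose that $\sigma_1,\dots,\sigma_{i-1}\in\cC$ have been chosen and that $(i-1)D<\dim V'$. Take a non-zero form
\[ s_i\in V'\cap V_{\sigma_1}\cap\dots\cap V_{\sigma_{i-1}}. \]
Let $\sigma_i\in\cC$ maximize $\|s_i\|(z_\sigma)$, and put $z_i=z_{\sigma_i}$. The required inequalities follow from \eqref{lower} and \eqref{upper}. The process runs for at least $b/(2D)\ge c_1aN/(4D)$ steps.
\end{proof}

\section{The geometric genus of subvarieties}

\begin{thm}\label{main}
There is a constant $c=c(F,d)>0$ such that the following holds for every $X=X_\Gamma$.
\begin{enumerate}
\item There is a dense open subset $U\subset X$ such that, for every subvariety $Z\subset X_{\overline F}$ of positive dimension meeting $U$, the restriction map
\[ H^0(X_{\overline F},K_X)\longrightarrow H^0(Z,K_X|_Z) \]
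has rank at least $c\,p_g(X)$.
\item Every subvariety $Z\subset X_{\overline F}$ of positive dimension through a very general point satisfies $p_g(Z)\ge c\,p_g(X)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $V=H^0(X,K_X)$ is non-zero.

\emph{Step 1: the exceptional locus.} Let $\mathrm{Gr}_m$ be the Grassmannian of subspaces of codimension $m$ in $V$. Let $P_m\subset\mathrm{Gr}_m\times X$ be the closed set of pairs $(V_0,x)$ such that all forms in $V_0$ vanish at $x$. Let $P_m^+\subset P_m$ be the closed subset where the fibres of $P_m\to\mathrm{Gr}_m$ have positive local dimension. Its image $B_m\subset X$ is closed. It contains every positive-dimensional subvariety of $X_{\overline F}$ on which the restriction map has rank at most $m$.

We have $B_0\ne X$ and $B_{\dim V}=X$. Let $m\ge1$ be minimal with $B_m=X$, and put $U=X\setminus B_{m-1}$. To prove (1) we must show that $m\ge c\,p_g(X)$. Since $p_g(X)\le N$ and $m\ge1$, it is enough to bound $m/N$ from below for large $N$.

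\emph{Step 2: a correspondence.} Let $X'$ be an irreducible component of $P_m^+$ that maps onto $X$, and let $Y\subset\mathrm{Gr}_m$ be its image. Take a point of $X'$ that lies on no other component of $P_m^+$. It lies on a positive-dimensional component of a fibre of $P_m\to\mathrm{Gr}_m$. That component is contained in $P_m^+$, and hence in $X'$. So $\dim Y<\dim X'$.

Suppose that $\dim X'>d$. Then the fibres of $X'\to X$ have positive dimension, and they embed in $\mathrm{Gr}_m$. So they all meet the preimage of a Pl\"ucker hyperplane not containing $Y$. Replace $X'$ by a component of this preimage that maps onto $X$, and replace $Y$ by its image. This lowers $\dim X'$ by one and $\dim Y$ by at least one. Repeating the operation, we obtain a subvariety $X'\subset P_m$ such that $\pi:X'\to X$ is surjective and generically finite, and such that the image $Y$ of $f:X'\to\mathrm{Gr}_m$ has dimension less than $d$.

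\emph{Step 3: the rank.} By Theorem \ref{waist} there is a point $y\in Y^\an$ such that $\Theta=S\cap\pi(f^{-1}(y))$ meets at least $c_0N$ closed chambers. Take $z_j$ and $s_i$ as in Theorem \ref{troprank}, with $t\ge c(c_0)N$. Choose points $x_j'\in f^{-1}(y)$ over the $z_j$. Choose a complete valued extension $F'$ of $\cH(y)$ into which all the fields $\cH(x_j')$ embed isometrically over $\cH(y)$.

We obtain a subspace $V_0\subset V\otimes F'$ of codimension $m$ and points $x_1,\dots,x_t\in X(F')$ at which all forms in $V_0$ vanish. Trivialize $K_X$ at each $x_j$ by a vector of norm one. Then the matrix $(s_i(x_j))$ has rank at most $m$, and its entries have absolute values $\|s_i\|(z_j)$.

Every permutation other than the identity sends some $i$ to some $j<i$. So, in the expansion of the determinant, the diagonal term has strictly larger absolute value than every other term. The determinant is therefore non-zero, and $m\ge t\ge c(c_0)N$. This proves (1).

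\emph{Step 4: adjunction.} We deduce (2) by the usual argument for covering families (compare \cite{BDELU17,EL20}). We work over $\overline F$. There are countably many smooth projective families $\mathcal Z\to T$ over smooth varieties, with morphisms $\mathcal Z\to X$, such that every subvariety of $X$ has a resolution among their fibres. Let $x\in U$ avoid the images of the non-dominant morphisms and the critical values of the dominant ones.

Let $Z\ni x$ have dimension $k\ge1$, and let $\widetilde Z$ be a resolution of $Z$ that is a fibre of some $\mathcal Z\to T$. At a general point of $\widetilde Z$, the map $\mathcal Z\to X$ is submersive and its restriction to $\widetilde Z$ is immersive. Replace $T$ by a suitable smooth subvariety of dimension $d-k$ through the point under $\widetilde Z$. Then $\mathcal Z\to X$ is \'etale at some point of $\widetilde Z$. Its Jacobian gives a non-zero map
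\[ K_X|_{\widetilde Z}\longrightarrow K_{\mathcal Z}|_{\widetilde Z}\cong K_{\widetilde Z}. \]
Hence $p_g(Z)\ge h^0(\widetilde Z,K_X|_{\widetilde Z})\ge c\,p_g(X)$ by (1).
\end{proof}

In particular, the components of the general fibre of any rational map from $X_{\overline F}$ to a variety of smaller dimension have geometric genus at least $c\,p_g(X)$. For pencils this bounds the Konno invariant of \cite{EL20}.

\para{Ball quotients.} Let $E$ be a CM field with maximal totally real subfield $E_0$. Let $D$ be a central division algebra of degree $d+1$ over $E$ with an involution of the second kind. Suppose that the involution has signature $(d,1)$ at one real place of $E_0$ and is definite at the others. Suppose also that $D$ has invariant $1/(d+1)$ at a finite place $w$ of $E$ that is split over $E_0$. For $d=2$ such a place always exists.

The connected components of the associated unitary Shimura varieties are compact quotients of the complex $d$-ball. Assume that the level is maximal at the place below $w$ and sufficiently small away from it. By Rapoport--Zink \cite[Chapter 6]{RZ96} and Varshavsky \cite{Var98}, the components are then isomorphic, under an isomorphism $\mathbf C\cong\overline{E_w}$, to varieties $X_\Gamma$ with $\Gamma\subset\PGL_{d+1}(E_w)$ torsion-free and cocompact. Theorem \ref{main} therefore gives the following.

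\begin{cor}\label{ball}
There is a constant $c>0$, depending only on $d$ and $E_w$, such that for every component $X$ at every such level, every positive-dimensional subvariety $Z$ through a very general point of $X$ satisfies $p_g(Z)\ge c\,p_g(X)$.
\end{cor}

\begin{rem}\label{sharp}
The order of growth cannot be improved for any value of $\dim Z$. Fix $\Gamma_0$, and let $\Gamma$ run through its subgroups of finite index. By Proposition \ref{iso}, Lemma \ref{rank} and \ref{drinfeld}(2), we have $c_1N/2\le p_g(X_\Gamma)\le N$ for large $N$. So $p_g(X_\Gamma)$ is comparable to $[\Gamma_0:\Gamma]$. The preimages of a fixed family of smooth $k$-dimensional complete intersections in $X_{\Gamma_0}$ form a covering family of $X_\Gamma$. Lifting a triangulation shows that their Betti numbers, and hence their geometric genera, are $O([\Gamma_0:\Gamma])$.
\end{rem}

\begin{thebibliography}{BDELU17}

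\bibitem[Abr96]{Abr96} D.~Abramovich, \emph{A linear lower bound on the gonality of modular curves}, Int. Math. Res. Not. (1996), no.~20.

\bibitem[BS24]{BS24} U.~Bader and R.~Sauer, \emph{Uniform waist inequalities in codimension two for manifolds with Kazhdan fundamental group}, arXiv:2407.19783.

\bibitem[Bak08]{Bak08} M.~Baker, \emph{Specialization of linear systems from curves to graphs}, Algebra Number Theory \textbf{2} (2008).

\bibitem[BDELU17]{BDELU17} F.~Bastianelli, P.~De~Poi, L.~Ein, R.~Lazarsfeld, and B.~Ullery, \emph{Measures of irrationality for hypersurfaces of large degree}, Compos. Math. \textbf{153} (2017).

\bibitem[Ber93]{Ber93} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem[Ber95]{Ber95} V.~G. Berkovich, \emph{The automorphism group of the Drinfeld half-plane}, C. R. Acad. Sci. Paris S\'er. I \textbf{321} (1995).

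\bibitem[Ber99]{Ber99} V.~G. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999).

\bibitem[Bru20]{Bru20} Y.~Brunebarbe, \emph{Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures}, arXiv:2007.12965.

\bibitem[Cas74]{Cas74} W.~Casselman, \emph{On a $p$-adic vanishing theorem of Garland}, Bull. Amer. Math. Soc. \textbf{80} (1974).

\bibitem[CKK15]{CKK15} G.~Cornelissen, F.~Kato, and J.~Kool, \emph{A combinatorial Li--Yau inequality and rational points on curves}, Math. Ann. \textbf{361} (2015).

\bibitem[dS01]{dS01} E.~de~Shalit, \emph{Residues on buildings and de Rham cohomology of $p$-adic symmetric domains}, Duke Math. J. \textbf{106} (2001).

\bibitem[DG20]{DG20} J.~van Dobben de Bruyn and D.~Gijswijt, \emph{Treewidth is a lower bound on graph gonality}, Algebr. Comb. \textbf{3} (2020).

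\bibitem[DKW18]{DKW18} D.~Dotterrer, T.~Kaufman, and U.~Wagner, \emph{On expansion and topological overlap}, Geom. Dedicata \textbf{195} (2018).

\bibitem[Dri76]{Dri76} V.~G. Drinfeld, \emph{Coverings of $p$-adic symmetric regions}, Funct. Anal. Appl. \textbf{10} (1976).

\bibitem[EL20]{EL20} L.~Ein and R.~Lazarsfeld, \emph{The Konno invariant of some algebraic varieties}, Eur. J. Math. \textbf{6} (2020); arXiv:1808.04331.

\bibitem[EK16]{EK16} S.~Evra and T.~Kaufman, \emph{Bounded degree cosystolic expanders of every dimension}, Proc. 48th ACM Symposium on Theory of Computing, 2016.

\bibitem[FL24]{FL24} M.~Fraczyk and B.~Lowe, \emph{Minimal submanifolds and waists of locally symmetric spaces}, arXiv:2412.01510.

\bibitem[Gar73]{Gar73} H.~Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. \textbf{97} (1973).

\bibitem[GL18]{GL18} T.~Gelander and A.~Levit, \emph{Invariant random subgroups over non-Archimedean local fields}, Math. Ann. \textbf{372} (2018); arXiv:1707.03578.

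\bibitem[GO19]{GO19} Z.~Grinbaum-Reizis and I.~Oppenheim, \emph{Curvature criterion for vanishing of group cohomology}, arXiv:1912.05839.

\bibitem[Gro10]{Gro10} M.~Gromov, \emph{Singularities, expanders and topology of maps. Part 2}, Geom. Funct. Anal. \textbf{20} (2010).

\bibitem[GRW16]{GRW16} W.~Gubler, J.~Rabinoff, and A.~Werner, \emph{Skeletons and tropicalizations}, Adv. Math. \textbf{294} (2016).

\bibitem[HM79]{HM79} R.~Howe and C.~Moore, \emph{Asymptotic properties of unitary representations}, J. Funct. Anal. \textbf{32} (1979).

\bibitem[HT02]{HT02} J.-M. Hwang and W.-K. To, \emph{Volumes of complex analytic subvarieties of Hermitian symmetric spaces}, Amer. J. Math. \textbf{124} (2002).

\bibitem[IS01]{IS01} A.~Iovita and M.~Spiess, \emph{Logarithmic differential forms on $p$-adic symmetric spaces}, Duke Math. J. \textbf{110} (2001).

\bibitem[JP14]{JP14} D.~Jensen and S.~Payne, \emph{Tropical independence I: Shapes of divisors and a proof of the Gieseker--Petri theorem}, Algebra Number Theory \textbf{8} (2014).

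\bibitem[KKL16]{KKL16} T.~Kaufman, D.~Kazhdan, and A.~Lubotzky, \emph{Isoperimetric inequalities for Ramanujan complexes and topological expanders}, Geom. Funct. Anal. \textbf{26} (2016).

\bibitem[KP19]{KP19} T.~Kaufman and O.~Parzanchevski, \emph{Free flags over local rings and powering of high dimensional expanders}, arXiv:1909.02473.

\bibitem[Kur80]{Kur80} A.~Kurihara, \emph{Construction of $p$-adic unit balls and the Hirzebruch proportionality}, Amer. J. Math. \textbf{102} (1980).

\bibitem[LY82]{LY82} P.~Li and S.-T. Yau, \emph{A new conformal invariant and its applications to the Willmore conjecture and the first eigenvalue of compact surfaces}, Invent. Math. \textbf{69} (1982).

\bibitem[Mem23]{Mem23} S.~Memariansorkhabi, \emph{Volumes of subvarieties of complex ball quotients and sparsity of rational points}, arXiv:2310.08060.

\bibitem[Mus78]{Mus78} G.~A. Mustafin, \emph{Nonarchimedean uniformization}, Math. USSR Sb. \textbf{34} (1978).

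\bibitem[Opp18]{Opp18} I.~Oppenheim, \emph{Local spectral expansion approach to high dimensional expanders part I: Descent of spectral gaps}, Discrete Comput. Geom. \textbf{59} (2018).

\bibitem[RZ96]{RZ96} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud., vol.~141, Princeton University Press, 1996.

\bibitem[SS91]{SS91} P.~Schneider and U.~Stuhler, \emph{The cohomology of $p$-adic symmetric spaces}, Invent. Math. \textbf{105} (1991).

\bibitem[ST97]{ST97} P.~Schneider and J.~Teitelbaum, \emph{An integral transform for $p$-adic symmetric spaces}, Duke Math. J. \textbf{86} (1997).

\bibitem[SeT93]{SeT93} P.~Seymour and R.~Thomas, \emph{Graph searching and a min-max theorem for tree-width}, J. Combin. Theory Ser. B \textbf{58} (1993).

\bibitem[Sou99]{Sou99} C.~Soul\'e, \emph{Perfect forms and the Vandiver conjecture}, J. Reine Angew. Math. \textbf{517} (1999).

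\bibitem[Var98]{Var98} Y.~Varshavsky, \emph{$p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES \textbf{87} (1998).

\end{thebibliography}

\end{document}
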